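# Poisson vertex algebras that cannot be quantised

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the chiral analogue of Kontsevich's quantisation theorem is false. For each $m\ge3$ there is a Poisson vertex algebra $P_m$, freely generated by two even fields, attached to the dihedral group of order $2m$. We prove that $P_m$ has no formal quantisation unless $m\in\{3,4,5,6,8,12\}$. Consequently, nondegenerate freely generated W-algebras of type $\mathcal W(2,m)$ can exist only for these six weights, at any central charge.

## 1. The problem and the results

Latyntsev's *Factorisation Quantum Groups* develops a chiral version of Drinfeld's theory and leaves the deformation of its examples to future work. In the ordinary theory, quantum objects are supplied by the general existence theorems of Etingof–Kazhdan and Kontsevich. The most basic existence question of the chiral theory goes back to Beilinson–Drinfeld [BD] and Tamarkin [T].

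> Does every Poisson vertex structure on an algebra of differential polynomials in finitely many variables admit a quantisation?

Put $R=\mathbb C[[\varepsilon]]$ and $\hbar=\varepsilon^\nu$ for some $\nu\ge1$. A **quantisation** of a Poisson vertex algebra $P$ is a topologically free $R$-module $V$, with a vacuum and $R$-bilinear products $a_{(n)}b$, such that:

- each $V/\varepsilon^NV$ is a vertex algebra;
- $a_{(n)}b\in\hbar V$ for $n\ge0$;
- $V/\varepsilon V$, with product $a_{(-1)}b$ and bracket $\hbar^{-1}[a_\lambda b]$, is $P$.

The usual definition has $\nu=1$. We assume no grading, conformal vector or bidifferential form.

**Previous results** (recalled from memory). Linear brackets are quantised by enveloping vertex algebras, and classical W-algebras by Feigin–Frenkel [FF]. Chiral differential operators have a Chern character obstruction, but it is global and vanishes on affine space [GMS, BD]. Obstruction theories were developed by Tamarkin, by Bakalov–De Sole–Heluani–Kac and by Butson–Nair. Khan–Zeng related the question to anomalies of three-dimensional holomorphic-topological theories. Direct computations [B, BFK, KW] treat $\mathcal W(2,m)$ for individual small $m$, with a primary generator and Jacobi identities imposed modulo null fields. I know of no previous answer to the question, and no bound on $m$ valid at all central charges.

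Let $P_m=\mathbb C[T^{(k)},W^{(k)}:k\ge0]$, with brackets
$$\{T_\lambda T\}=(\partial+2\lambda)T,\qquad \{T_\lambda W\}=(\partial+m\lambda)W,\qquad \{W_\lambda W\}=(\partial+2\lambda)T^{m-1}.$$
These brackets are known from classical W-gravity and from Dubrovin's work on Coxeter orbit spaces [D].

**Theorem A.** *If $m\ge3$ and $m\notin\{3,4,5,6,8,12\}$, then $P_m$ has no quantisation.*

Thus the question has a negative answer, and there is no universal chiral quantisation formula.

**Theorem B.** *Let $\mathcal W$ be a vertex algebra freely generated by a conformal vector $L$, of any central charge, and a vector $W$ of integer weight $m\ge3$. Let $F$ be the class of $W_{(1)}W$ in $\mathcal W/C_2\mathcal W=\mathbb C[L,W]$. If $2LF-m^2W^2$ is not a perfect square, then $m\in\{3,4,5,6,8,12\}$.*

The proof shows that near each mirror of the dihedral group, any quantisation is Virasoro $\otimes$ Heisenberg. This gives exact flat coordinates on the space of highest weights. The level-one singular vectors along the mirrors must fit together globally, which forces a trigonometric identity that almost never holds.

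## 2. Conventions and charts

Let $\mathfrak h=\mathbb C^2$ have orthonormal coordinates $x,y$, and put
$$s=x^2+y^2,\qquad w=\tfrac12\big((y+ix)^m+(y-ix)^m\big).$$
These generate the invariants of the dihedral group $\Gamma$ of order $2m$. Under the brackets $\{x_\lambda x\}=\{y_\lambda y\}=\lambda$, $\{x_\lambda y\}=0$, the functions $T=s/2$ and $W=2^{1-m/2}w/m$ satisfy the relations of $P=P_m$. In particular $P$ is a Poisson vertex algebra.

Let $X=\mathfrak h/\Gamma=\mathbb C^2_{T,W}$. The image of the mirrors is $\Delta=\{4T^m=m^2W^2\}$. For a local biholomorphism $U\to X$, put $P(U)=\mathcal O(U)[T^{(k)},W^{(k)}:k\ge1]$.

Real orthonormal coordinates are *adapted* to a mirror if that mirror is $x=0$. Put $\tau=x^2/2$. A **chart** is a domain $U=B_1\times B_2$ in the coordinates $(\tau,y)$, where $B_1\ni0$ is convex, $B_2\not\ni0$ is a disc, and the preimage of $U$ in $\mathfrak h$ meets no other mirror. Then $U\to X$ is a local biholomorphism, and
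$$\{\tau_\lambda\tau\}=(\partial+2\lambda)\tau,\qquad\{\tau_\lambda y\}=0,\qquad\{y_\lambda y\}=\lambda.$$

Charts cover $X\setminus0$. Indeed, if a nonzero point of $\mathfrak h$ is a multiple of a real vector, choose a mirror nearest to that vector; otherwise choose any mirror. The segment $(tx,y)$, $0\le t\le1$, meets no other mirror, and we thicken its image.

On a quantisation, write $a_{[n]}b=\hbar^{-1}a_{(n)}b$ for $n\ge0$ and $\{a_\lambda b\}=\sum\lambda^na_{[n]}b/n!$. We use the same notation classically. The operator $a_{[0]}$ is a derivation of all the structure. Call $a$ a **Casimir** if $a_{[0]}=0$.

We use exactness of the variational complex on convex domains [O, Ch. 5; BDK]. Here $D_f$ denotes the Fréchet derivative.

- **(V0)** An element with zero variational derivatives is a constant plus a total derivative.
- **(V1)** If $D_f=D_f^*$, then $f$ is a variational derivative.
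- **(V2)** A skew-adjoint operator that is closed as a variational 2-form equals $D_f-D_f^*$ for some $f$.

The homotopy formulas proving (V1) and (V2) allow other fields as parameters.

In §§3–7, $V$ is a quantisation of $P$.

## 3. Localisation

List the variables $T^{(k)},W^{(k)}$ as $z_1,z_2,\dots$, by increasing $k$. Call a multilinear operation on $P[[\varepsilon]]$ or $P(U)[[\varepsilon]]$ **differential** if, modulo each $\varepsilon^N$ and on arguments involving only $z_1,\dots,z_r$, it is a polydifferential operator of finite order. This notion is independent of coordinates and stable under composition. Since polynomials realise all finite jets, we have the following principle.

**(P)** *An identity between differential operations holds as soon as it holds for polynomial arguments.*

**Lemma 1.** *There is an identification $V=P[[\varepsilon]]$ under which all products $a_{(n)}b$ are differential. For fixed $N,r$ and all large $n$, the $n$-th product vanishes modulo $\varepsilon^N$ on $\mathbb C[z_1,\dots,z_r]$.*

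*Proof.* Choose lifts $\hat z_j$, put $Z_j=(\hat z_j)_{(-1)}$, and define $\sigma(z^\alpha)=Z_1^{\alpha_1}Z_2^{\alpha_2}\cdots1$. This gives an isomorphism $P[[\varepsilon]]\to V$.

Work in $V_N=V/\varepsilon^NV$. Let $\mathfrak g$ be the span of all modes and $\mathcal A$ the algebra they generate. The commutator formula gives $[\mathfrak g,\mathfrak g]\subset\varepsilon\mathfrak g$. Put $E(\xi)=e^{\xi_1Z_1}\cdots e^{\xi_rZ_r}$, so that $E(\xi)1=\sigma(e^{\xi\cdot z})$. By nilpotence, conjugation by $E(\xi)$ preserves $\mathcal A[\xi,\eta]$, and
$$E(\xi)E(\eta)\in\mathcal A[\xi,\eta]\,E(\xi+\eta),\qquad \partial_{\xi_j}E(\xi)\in(Z_j+\varepsilon\mathcal A[\xi])\,E(\xi).$$

We first claim
$$\mathcal A[\xi]\,E(\xi)V_N=\sigma\big(P[\varepsilon,\xi]\,e^{\xi\cdot z}\big).\tag{1}$$
The inclusion $\supset$ follows by differentiating in $\xi$. Every element of the left side is killed by all sufficiently long products of the operators $\partial_{\xi_j}-Z_j$. Indeed, each such operator either lowers the degree in $\xi$, or gains a factor $\varepsilon$ while raising that degree by a bounded amount. Conversely, a series killed by all long products is congruent modulo $\varepsilon$ to an element of $P[\xi]e^{\xi\cdot z}$. Subtract its lift, divide by $\varepsilon$, and induct on $N$. This proves (1).

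Normal ordering gives $Y(E(\xi)1,t)=E_+(t)E_-(t)$, where
$$E_+(t)=e^{t\partial}E(\xi)e^{-t\partial},\qquad E_-(t)=e^{\xi_r\hat z_r(t)_-}\cdots e^{\xi_1\hat z_1(t)_-},$$
and $a(t)_-=\sum_{n\ge0}a_{(n)}t^{-n-1}$. Each coefficient of $E_+(t)$ lies in $\mathcal A[\xi]E(\xi)$.

Put $\mathcal M=\mathcal A[\xi,\eta]E(\eta)1=E(\eta)V_N[\xi,\eta]$. The operator $E(\eta)^{-1}a_{(n)}E(\eta)$ is congruent to $a_{(n)}$ modulo $\varepsilon$. It is a combination of modes $b_{(n')}$, with $b$ in a finite set independent of $n$ and with $n-n'$ bounded. Hence $a(t)_-\mathcal M\subset\varepsilon\mathcal M[t^{-1}]$, and so $E_-(t)E(\eta)1\in\mathcal M[t^{-1}]$.

By (1), $Y(\sigma e^{\xi\cdot z},t)\,\sigma e^{\eta\cdot z}$ is therefore a Laurent series in $t$ with coefficients in $\sigma(P[\varepsilon,\xi,\eta]e^{(\xi+\eta)\cdot z})$. This is the assertion. ∎

The same operators define products on $V(U)=P(U)[[\varepsilon]]$. By (P), $V(U)$ is a quantisation of $P(U)$, compatibly with restriction. On a product domain, a derivation of $V(U)$ that kills lifts of the two coordinates is zero, as one sees from its leading term in $\varepsilon$.

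## 4. Normal form along a mirror

Fix a chart $U$ and put $P_\tau=\mathcal O(B_1)[\tau',\tau'',\dots]$. The first lemma is a version of the Darboux theorem for Hamiltonian operators; compare [G].

**Lemma 2.** *If a lift $\hat y$ of $y$ satisfies $\{\hat y_\lambda\hat y\}\equiv\lambda\pmod{\varepsilon^k}$, with $k\ge1$, then a correction of order $\varepsilon^k$ makes this hold modulo $\varepsilon^{k+1}$.*

*Proof.* Write the error as $\varepsilon^k\phi(\lambda)$. Adjoin a variable $\psi$ with $\partial\psi=y-y_*$, where $y_*\in B_2$. For $f\in P(U)$, with Fréchet derivatives taken in $\psi$,
$$\{y_\lambda f\}=D_f(\lambda),\qquad\{f_\lambda y\}=-D_f^*(\lambda).$$
Skew-symmetry says that $\phi(\partial)$ is skew-adjoint. The Jacobi identity gives
$$\{y_\lambda\phi(\mu)\}-\{y_\mu\phi(\lambda)\}=\{\phi(\lambda)_{\lambda+\mu}y\},$$
which says that it is closed. By (V2), $\phi=D_f-D_f^*$ with $f\in P(U)[\psi]$.

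It remains to remove $\psi$ from $f$. The operator $\partial_\psi$ commutes with $\partial$ and kills $\phi$. By (V1), $\partial_\psi f=\delta g/\delta\psi$ for some $g$. Choose $g_1$ with $\partial_\psi g_1=g$. Then $f_1=f-\delta g_1/\delta\psi$ lies in $P(U)$ and still satisfies $\phi=D_{f_1}-D_{f_1}^*$. Replace $\hat y$ by $\hat y-\varepsilon^kf_1$. ∎

The operator $H=\tau_{[1]}$ on $P_\tau$ gives $\tau^{(k)}$ weight $k+2$. For each integer $j$, solving the Euler equation on $B_1$ shows that
$$P_\tau=\ker(H-j)\oplus\operatorname{im}(H-j),$$
with $H-j$ bijective on the second summand. The kernel is zero for $j<0$ and $j=1$. For $j=0,2,3$ it is spanned by $1,\tau,\tau'$ respectively.

**Lemma 3.** *Every derivation $\zeta$ of the Poisson vertex algebra $P_\tau$ has the form $h_{[0]}$.*

*Proof.* Let $f=\zeta\tau$. Then $f_{[0]}=[\zeta,\tau_{[0]}]=[\zeta,\partial]=0$. With $u=\delta f/\delta\tau$, this gives $(2\tau\partial+\tau')u=0$. So $\tau u^2$ is constant, and it vanishes at $\tau=0$. Thus $u=0$, and $f=\text{const}+\partial g$ by (V0).

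Now $[\zeta,H]=f_{[1]}=-g_{[0]}$. Put $h=(H-1)^{-1}g$, so that $[H,h_{[0]}]=g_{[0]}$. Then $\zeta-h_{[0]}$ commutes with $H$, so it sends $\tau$ to $a\tau$ for some $a\in\mathbb C$. By the first paragraph, $a\tau$ is a Casimir. Hence $a=0$. ∎

**Proposition 4.** *There are lifts $\hat\tau,\hat y\in V(U)$ and $\gamma\in\varepsilon R$ such that*
$$\{\hat y_\lambda\hat y\}=\lambda,\qquad\{\hat y_\lambda\hat\tau\}=0,\qquad\{\hat\tau_\lambda\hat\tau\}=(\partial+2\lambda)\hat\tau+\gamma\lambda^3.$$
*On any small $(x,y)$-bidisc $U'\subset U\setminus\{\tau=0\}$ there is a lift $\hat x$ such that:*

1. *the Casimirs of $V(U')$ are $R+R\hat x+R\hat y+\partial V(U')$;*
2. *$\hat\tau-\frac12\hat x_{(-1)}\hat x\in R+R\hat x+\partial V(U')$.*

*Proof.* **The field $\hat y$.** Suppose $\{\hat y_\lambda\hat y\}\equiv\lambda$ and $\hat y_{[0]}\equiv0$ modulo $\varepsilon^k$. Apply Lemma 2. Then $\varepsilon^{-k}\hat y_{[0]}$ induces a derivation of $P(U)$ killing $y$. It preserves the commutant $P_\tau$ of $y$, so by Lemma 3 it equals $h_{[0]}$ with $h\in P_\tau$. Replacing $\hat y$ by $\hat y-\varepsilon^kh$ gives both congruences modulo $\varepsilon^{k+1}$. Pass to the limit.

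**Its commutant.** The operators $\hat y_{[n]}$, $n\ge1$, commute and reduce to $n!\,\partial/\partial y^{(n-1)}$. By the Poincaré lemma, applied order by order, each element of $P_\tau$ lifts to their joint kernel $C$. Thus $C$, the commutant of $\hat y$, is a quantisation of $P_\tau$.

**The field $\hat\tau$.** Lemma 3, applied order by order, gives a lift $\tau_1\in C$ of $\tau$ with $(\tau_1)_{[0]}=\partial$ on $C$. The operator $\hat H=(\tau_1)_{[1]}$ deforms $H$ and satisfies
$$[\hat H,\partial]=\partial,\qquad[\hat H,a_{[n]}]=(\hat Ha)_{[n]}-(n+1)a_{[n]}.$$
Perturbing the simple eigenvalue $2$ gives a lift $\hat\tau\in C$ with $\hat H\hat\tau=\mu\hat\tau$ and $\mu\equiv2$. Then $\hat\tau_{[n]}\hat\tau$ is killed by $\hat H-(2\mu-n-1)$, which reduces to $H-(3-n)$.

For $n=0,1,3$, this operator is injective on the quotient of $C$ by $R\partial\hat\tau$, $R\hat\tau$, $R$ respectively. For other $n\ge0$ it is injective on $C$. Hence $\{\hat\tau_\lambda\hat\tau\}=a\partial\hat\tau+b\lambda\hat\tau+\gamma\lambda^3$, with $a\equiv1$ and $\gamma\equiv0$. Skew-symmetry gives $b=2a$. Rescale $\hat\tau$.

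**The field $\hat x$.** Let $C'$ be the commutant of $\hat y$ over $U'$. The proof of Lemma 2, applied in $C'$, gives $\hat x\in C'$ with $\{\hat x_\lambda\hat x\}=\lambda$. It is a Casimir because $\hat x_{[0]}$ kills $\hat x$ and $\hat y$.

A classical Casimir has constant variational derivatives in $x,y$. So (V0) and induction in $\varepsilon$ give assertion 1. Likewise, the Casimirs in $C'$ are $R+R\hat x+\partial C'$.

Finally, both $(\hat\tau+\frac12\hat y_{(-1)}\hat y)_{[0]}$ and $\frac12(\hat x_{(-1)}\hat x+\hat y_{(-1)}\hat y)_{[0]}$ equal $\partial$, since each agrees with $\partial$ on lifts of coordinates. So $\hat\tau-\frac12\hat x_{(-1)}\hat x\in C'$ is a Casimir, which gives assertion 2. ∎

## 5. Highest weights and level one

Define the differential operation
$$a*b=\operatorname{Res}_t\frac{e^t}{e^t-1}Y(a,t)b.$$
It reduces to the commutative product modulo $\varepsilon$.

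Let $\hat u=(\hat u_1,\hat u_2)$ lift a coordinate system $u$. List the $u_i^{(k)}$ as $z_j$ and the $\partial^k\hat u_i$ as $\hat z_j$, and put
$$\sigma_{\hat u}(z^\alpha)=(\hat z_1*)^{\alpha_1}(\hat z_2*)^{\alpha_2}\cdots1.$$
Each operator $\hat z_j*$ is $z_j$ plus $\varepsilon$ times a differential operator. Exponentiating order by order shows that, modulo $\varepsilon^N$, $\sigma_{\hat u}(e^{\xi\cdot z})$ is $e^{\xi\cdot z}$ times a polynomial in $\xi$. So $\sigma_{\hat u}$ extends to an invertible differential operator. Let
$$\pi_{\hat u}:V(U)\to\mathcal O(U)[[\varepsilon]]$$
be $\sigma_{\hat u}^{-1}$ followed by setting all derivative variables to zero.

Fix global lifts $\hat T,\hat W\in V$. Write
$$\bar a=\pi_{(\hat T,\hat W)}(a),\qquad G(a,b)=\overline{\{a_\lambda b\}|_{\lambda=1}}.$$
These operations are globally defined, and $a\mapsto\bar a$ is surjective.

In a chart, use $\bar\tau,\bar y$, the images of $\hat\tau,\hat y$, as coordinates on $\mathcal O(U)[[\varepsilon]]$. Put $\tau_*=-\gamma/2$. All substitutions below are understood by Taylor expansion in $\varepsilon$.

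**Lemma 5.** *In a chart, $\overline{a*b}=\bar a\bar b$ and $\overline{\partial a}=0$. There are differential maps $\ell:V(U)\to\mathcal O(U)[[\varepsilon]]^2$ and $\omega:V(U)\to\mathrm{Mat}_2(\mathcal O(U)[[\varepsilon]])$ such that*
$$G(a,b)=G(a,\hat\tau)\ell_1(b)+G(a,\hat y)\ell_2(b),\qquad\ell(c_{(0)}b)=\omega(c)\ell(b).\tag{2}$$
*On the curve $\bar\tau=\tau_*$, with $e_1=(1,0)^t$,*
$$G(a,\hat\tau)=0,\qquad\omega(c)e_1=\big(\bar c(\tau_*+\hbar,\bar y)-\bar c(\tau_*,\bar y)\big)e_1.\tag{3}$$

*Proof.* First use $\pi'=\pi_{(\hat\tau,\hat y)}$ in place of the bar, with coordinates $\tau,y$.

Let $V^\circ$ be the vertex subalgebra generated by $\hat\tau,\hat y$. It has the ordered $*$-monomials as a basis. After extending scalars, it is the tensor product of a universal Virasoro algebra and a Heisenberg algebra.

Zhu's change to the cylinder coordinate [Z, §§2.1, 4.2] equips its highest weight modules with modes $a_n$, lowering the level by $n$, such that
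$$(\partial a)_n=-na_n,\qquad[a_k,b_n]=\big([a_\lambda b]|_{\lambda=k}\big)_{k+n}.$$
Moreover $(a*b)_0=a_0b_0$ on highest weight vectors.

Take the universal Verma module, with $\hat\tau_0v=\tau v$ and $\hat y_0v=yv$. Evaluating on $*$-monomials gives $a_0v=\pi'(a)v$. This proves the first two identities on $V^\circ$. It also gives $a_1b_{-1}v=\hbar G(a,b)v$.

Level one has basis $e_1=\hat\tau_{-1}v$, $e_2=\hat y_{-1}v$. Let $\ell(b)$ be the coordinate vector of $b_{-1}v$, and let $\omega(c)$ be the matrix of $c_0-\pi'(c)$ on level one. Then (2) is immediate. Since $\hat\tau_1e_1=\hbar(2\tau+\gamma)v$, the vector $e_1$ is singular at $\tau=\tau_*$, with weight $(\tau_*+\hbar,y)$. This gives (3).

We have $\ell_2(b)=G(\hat y,b)$ and $(2\tau+\gamma)\ell_1(b)=G(\hat\tau,b)$. A differential operator whose values on all polynomials are divisible by $2\tau+\gamma$ has coefficients divisible by it. So $\ell$ is differential. So is $\omega$, whose columns are $\ell(c_{(0)}\hat\tau)$ and $\ell(c_{(0)}\hat y)$. By (P), all the identities extend to $V(U)$.

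Finally, let $\varphi$ be the substitution automorphism $T\mapsto\pi'\hat T$, $W\mapsto\pi'\hat W$. Then $\pi'(a)=\varphi(\bar a)$ on $*$-monomials in $\hat T,\hat W$ and their derivatives, hence everywhere by (P). Apply $\varphi^{-1}$. ∎

The next lemma is the global constraint on singular vectors.

**Lemma 6.** *Let $I\subset\mathcal O(X)[[\varepsilon]]$ be the ideal generated by $G(\hat T,\hat T)$ and $G(\hat T,\hat W)$. Then $R+I=\mathcal O(X)[[\varepsilon]]$. For $g\in I$ and $f\in\mathcal O(X)[[\varepsilon]]$, there is $F\in\mathcal O(X)[[\varepsilon]]$ such that, in every chart,*
$$g(\tau_*,\bar y)\,\big(f(\tau_*+\hbar,\bar y)-f(\tau_*,\bar y)\big)=F(\tau_*,\bar y).$$

*Proof.* The generators of $I$ reduce to $2T$ and $mW$, so the first claim follows by successive approximation.

Choose $c\in V(X)$ with $\bar c=f$. Put $(u_1,u_2)=(\hat T,\hat W)$ and $\mathbf G=(G(u_i,u_j))$. Since $\det\mathbf G\equiv4T^m-m^2W^2$, the matrix
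$$\Omega=\mathbf G^{-1}\big(G(u_i,c_{(0)}u_j)\big)$$
is defined on $X\setminus\Delta$.

In a chart, $J=(\ell(\hat T),\ell(\hat W))$ reduces to the Jacobian matrix of $(T,W)$ in $(\tau,y)$, so it is invertible. By (2), $\Omega=J^{-1}\omega(c)J$. Thus $\Omega$ is holomorphic on $X\setminus0$. By Hartogs' theorem, applied to each coefficient of $\varepsilon$, it is holomorphic on $X$.

Let $\mathbf n=(G(\hat T,\hat W),-G(\hat T,\hat T))^t$. By (2),
$$G(\hat T,\hat\tau)(J\mathbf n)_1+G(\hat T,\hat y)(J\mathbf n)_2=0.$$
On $\bar\tau=\tau_*$ the first term vanishes, and $G(\hat T,\hat y)\equiv y$ is invertible. So there $J\mathbf n$ is a multiple of $e_1$, and (3) gives
$$\Omega\mathbf n=\big(f(\tau_*+\hbar,\bar y)-f(\tau_*,\bar y)\big)\mathbf n.$$
Write $g=\mathbf a\,\mathbf n$ for a global row vector $\mathbf a$, and take $F=\mathbf a\,\Omega\,\mathbf n$. ∎

## 6. Flat coordinates

**Proposition 7.** *There exist $s_0\in R$ and, for each mirror, elements $p,\delta\in\varepsilon R$ with $\delta\ne0$, having the following property. For each $f\in\mathbb C[\mathfrak h]^\Gamma$ there is $F\in\mathcal O(\mathbb C^2)[[\varepsilon]]$, the same for all mirrors, such that*
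$$(y^2+p-s_0)\Big(f(\sqrt{p+\delta},y)-f(\sqrt p,y)\Big)=F\big(y^2+p,\;w(\sqrt p,y)\big).\tag{4}$$
*Here $f$ and $w$ are written in coordinates adapted to the mirror, so they are even in $x$.*

*Proof.* Let $\mathcal L\subset\mathcal O[[\varepsilon]]$ be the sheaf on $X\setminus\Delta$ of functions that are locally of the form $\bar a$ with $a$ a Casimir. By Proposition 4, it is a local system of free $R$-modules with local basis $1,\bar x,\bar y$.

Since $\hat x*\hat x-\hat x_{(-1)}\hat x\in R$, the same proposition gives $\bar\tau=\frac12\bar x^2+a_1\bar x+a_0$ with $a_i\in\varepsilon R$. Complete the square and continue analytically. In each chart, away from the mirror, $\mathcal L$ then has the basis
$$1,\qquad\bar y,\qquad\sqrt{2\bar\tau+\kappa}\equiv x,$$
for some $\kappa\in\varepsilon R$.

Pull $\mathcal L$ back to the complement of the mirrors in $\mathfrak h$. The displayed basis is single-valued around each mirror. Meridians normally generate the fundamental group of this complement, so the pullback is constant.

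Its module of sections carries an action of $\Gamma$ and reduces to $\mathbb C\oplus\mathfrak h^*$ modulo $\varepsilon$. By averaging, choose a $\Gamma$-equivariant linear lift of $\mathfrak h^*$, written $x\mapsto\mathbf x$, $y\mapsto\mathbf y$. In a chart, parity under the reflection forces
$$\mathbf x=a\sqrt{2\bar\tau+\kappa},\qquad\mathbf y=b\bar y+b',$$
with $a,b\in1+\varepsilon R$ and $b'\in\varepsilon R$.

For invariant $f$, the function $\mathbf f=f(\mathbf x,\mathbf y)$ descends to $X\setminus\Delta$. In each chart it is a polynomial in $\bar\tau,\bar y$. So it extends to $X\setminus0$, and by Hartogs' theorem to $X$. In particular $\mathbf s,\mathbf w$ are global coordinates on $\mathcal O(X)[[\varepsilon]]$.

Choose $s_0$ with $\mathbf s-s_0\in I$, and fix one chart for each mirror. On $\bar\tau=\tau_*$ we have $\mathbf x^2=p:=a^2(2\tau_*+\kappa)$. Shifting $\bar\tau$ by $\hbar$ fixes $\mathbf y$ and adds $\delta:=2a^2\hbar$ to $\mathbf x^2$. Lemma 6 now gives (4) for $y$ in a disc. Every coefficient of $\varepsilon$ on either side is entire in $y$, so (4) holds identically. ∎

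## 7. Proof of Theorem A

Let $K$ be an algebraic closure of $\mathbb C((\varepsilon))$. Call two $n$-element multisets **close** if they share at least $n-1$ elements. We use two elementary facts.

**(a)** Let $\Phi\in R[u]$ be monic and congruent to a power of $u$ modulo $\varepsilon$. If $\Phi$ divides a polynomial in $\mathbb C[[u,\varepsilon]]$, then it divides it in $R[u]$. This is uniqueness in Weierstrass division.

**(b)** Let $S=\{t_1<\dots<t_n\}\subset\mathbb R_{>0}$ with $n\ge2$. If $pS$ and $p'S$ are close for some $p\ne p'$ in $K$, then $S$ is a geometric progression. Indeed, a common element shows that $q=p/p'$ is a positive real number, and we may assume $q>1$. Then $qt_n\notin S$ and $t_1\notin qS$, so $qt_k=t_{k+1}$ for all $k<n$.

### Odd $m=2n+1\ge7$

We have
$$w(x,y)=y\prod_{k=1}^n(y^2-t_kx^2),\qquad t_k=\tan^2(k\pi/m).$$
Take $f=w$ in (4), and subtract the same identity with $y$ replaced by $-y$. Since $w$ divides $F(s,w)-F(s,-w)$, fact (a) shows that
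$$w(\sqrt p,y)\quad\text{divides}\quad(y^2+p-s_0)\,w(\sqrt{p+\delta},y).$$
So $\{pt_k\}$ and $\{(p+\delta)t_k\}$ are close, and (b) gives $t_1t_3=t_2^2$. With $\theta=\pi/m$, this says $\tan\theta\tan3\theta=\tan^22\theta$, that is,
$$\frac{\cos2\theta-\cos4\theta}{\cos2\theta+\cos4\theta}=\frac{1-\cos4\theta}{1+\cos4\theta}.$$
This forces $\cos4\theta=0$, which is impossible for odd $m$.

### Even $m=2n\ge10$

**Step 1: two close multisets.** Write $w=\phi(s,x^2)$, where $\phi$ is homogeneous of degree $n$ and $\phi(s,0)=s^n$. In coordinates adapted to an adjacent mirror, $w=-\phi(s,x^2)$. Let $p_i,\delta_i$ be the constants of these two mirrors, and put
$$\Phi(s)=\phi(s,p_1)+\phi(s,p_2).$$

Write (4) for each mirror in the variable $s=y^2+p_i$, and subtract. The difference of the right sides is divisible by $\Phi$. For $f=s$, it follows that $\Phi$ divides $(s-s_0)(\delta_1-\delta_2)$. Hence $\delta_1=\delta_2=:\delta$. For $f=w$, it follows that $\Phi$ divides $(s-s_0)\widetilde\Phi$, where
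$$\widetilde\Phi(s)=\phi(s+\delta,p_1+\delta)+\phi(s+\delta,p_2+\delta).$$
So the root multisets of $\Phi$ and $\widetilde\Phi$ are close.

Put $\alpha=\frac14(\sqrt{p_1}-\sqrt{p_2})^2$ and $\beta=\frac14(\sqrt{p_1}+\sqrt{p_2})^2$. Let $S$ consist of the numbers
$$t_k=\tan^2\big((2k-1)\theta\big),\qquad 1\le k\le n,\qquad\theta=\frac{\pi}{2m}.$$
Then $S=S^{-1}$, and
$$\Phi(s)=2\prod_{t\in S}\big(s-\alpha-\beta-\alpha/t-\beta t\big).\tag{5}$$
To check (5) for generic complex $p_i$, write $\sqrt{p_i}=\sqrt s\sin\vartheta_i$. Then $\Phi=s^n(\cos m\vartheta_1+\cos m\vartheta_2)$. This vanishes when $\vartheta_1-\vartheta_2=2\chi$ with $\chi=(2k-1)\theta$, which gives the root $s=\alpha/\sin^2\chi+\beta/\cos^2\chi$.

Define $\alpha',\beta'$ in the same way from $p_i+\delta$. Then
$$\alpha'+\beta'=\alpha+\beta+\delta,\qquad\alpha'\beta'=\alpha\beta.$$
By (5), the multisets $\{\alpha/t+\beta t\}$ and $\{\alpha'/t+\beta't\}$ are close.

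**Step 2: reduction to real numbers.** Put $r_j=\log(t_{j+1}/t_1)$ for $0\le j<n$. The gaps are
$$r_j-r_{j-1}=\int_{(2j-1)\theta}^{(2j+1)\theta}\frac{4\,du}{\sin2u}.$$
The integrand is strictly convex and symmetric about $\pi/4$. Since $n\ge5$, the second and third gaps are smaller than the first:
$$r_2<2r_1,\qquad r_3<r_1+r_2.\tag{6}$$
In particular $S$ is not a geometric progression.

If $\alpha\beta=0$, the symmetry $S=S^{-1}$ lets us assume $\alpha=\alpha'=0$. This contradicts (b).

So write $(\alpha,\beta)=(g/z,gz)$ and $(\alpha',\beta')=(g/z',gz')$, with $g\ne0$ and $z'\ne z^{\pm1}$. Divide the close multisets by $g$ and pull them back along $u\mapsto u+u^{-1}$. In the group ring $\mathbb Z[K^\times]$ we obtain, for some $a,b$,
$$\Big(\sum_{t\in S}[t]\Big)\big([z]+[1/z]-[z']-[1/z']\big)=[a]+[1/a]-[b]-[1/b].\tag{7}$$

Project to $\mathbb Z[K^\times/\mathbb R_{>0}]$. The coefficients on the left become multiples of $n\ge5$, while those on the right have absolute value at most $2$. So both projections vanish. After possibly inverting $z'$, we have $z'\in z\mathbb R_{>0}$.

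If $z^2\notin\mathbb R_{>0}$, restricting (7) to the coset $z\mathbb R_{>0}$ shows that $zS$ and $z'S$ are close. This again contradicts (b). Hence $z,z'$ are real, and after changing the sign of $g$ they are positive. The left side of (7) is then a nonzero element of the domain $\mathbb Z[\mathbb R_{>0}]$, so $a,b$ are positive too.

**Step 3: comparison of exponents.** Write $[e^r]=q^r$ and $\Sigma=\sum_jq^{r_j}$. Factoring both sides of (7) and normalising the lowest terms gives
$$\Sigma\cdot(1-q^{d})(1-q^{d'})=(1-q^{D})(1-q^{D'}),$$
with $0<d\le d'$ and $0<D\le D'$.

If $d=D$, then $\Sigma\cdot(1-q^{d'})=1-q^{D'}$. The $r_j$ would form an arithmetic progression, contrary to (6). So $d\ne D$, and comparing the lowest nonconstant terms gives $d\ge r_1$.

The right side has positive coefficients only at its two extreme exponents. So each $r_j$ with $j\ge1$ equals $r_i+d$ or $r_i+d'$ for some $i<j$. Taking $j=1,2,3$ and using (6), we find successively
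$$d=r_1,\qquad d'=r_2,\qquad r_3=2r_1.$$

The last equation says $\tan\theta\tan7\theta=\tan^23\theta$, or equivalently $\cos8\theta=\cos^26\theta$. With $u=\cos4\theta=\cos(2\pi/m)$, this becomes
$$(u-1)(4u^2-3)=0.$$
Therefore $m=12$. This proves Theorem A. ∎

## 8. Proof of Theorem B

Let $\mathcal W_{\le k}$ be spanned by the normally ordered monomials of degree at most $k$, where $\deg\partial^jL=2$ and $\deg\partial^jW=m$. By free generation, $\operatorname{gr}\mathcal W$ is the algebra of differential polynomials in $L,W$.

Conformal weights and skew-symmetry show that, modulo terms of lower degree,
$$[L_\lambda L]=(\partial+2\lambda)L,\qquad[L_\lambda W]=(\partial+m\lambda)W,\qquad[W_\lambda W]=(\lambda+\tfrac12\partial)F.$$
These brackets lower degree by at least two, and by the Wick formula so do all brackets. Hence the completed Rees algebra of this filtration is a quantisation of $\operatorname{gr}\mathcal W$, with $\hbar=\varepsilon^2$.

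By weight, $F=aL^{m-1}+bL^{m/2-1}W$, where the second term is absent for odd $m$. Replacing $W$ by $W-bm^{-2}L^{m/2}$ changes $F$ to $a'L^{m-1}$, with $a'=a+b^2/(2m^2)$. The hypothesis says exactly that $a'\ne0$. After rescaling $W$ we get $\operatorname{gr}\mathcal W\cong P_m$, and Theorem A applies. ∎

## 9. The six remaining weights

For $m=3,4,6$, quantisations exist: they come from the principal W-algebras of types $A_2,B_2,G_2$ [FF]. **I do not prove existence for $m=5,8,12$.**

The following consistency check is not used in any proof. For these three weights, the divisibility conditions of §7 can be solved explicitly. In the usual free-field normalisation, $\delta=2$ and the central charge is $c=2-12s_0$. The solutions give:

| $m$ | $c$ |
|---|---|
| 5 | $134\pm60\sqrt5$ |
| 8 | $350\pm252\sqrt2$ |
| 12 | $806\pm468\sqrt3$ |

The first two rows match the sporadic irrational central charges that I recall from the direct computations of [B, BFK, KW]. The third suggests a sporadic algebra $\mathcal W(2,12)$, whose existence I leave open.
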